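\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,dsfont,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\one}{\mathds{1}}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}

\begin{document}
\title[Sadovskii Patches for the Generalized SQG Equation]{Sadovskii Patches for the Generalized SQG Equation:\\ the Sharp Range of Existence and the Contact Angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study pairs of opposite patches that travel in contact with each other under the generalized SQG equation with kernel $|x|^{-\al}$, $0<\al<2$. Among patches of finite perimeter, such a pair exists if and only if $\al<1$. Every such pair is bounded by smooth arcs that meet the line of contact at an explicit acute angle. For the SQG equation ($\al=1$) we also find the exact range of speeds of traveling pairs. The touching pairs are constructed by adapting the fixed-point method of Huang, Tong and Zheng.
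\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem formulation and main results}
For $0<\al<2$, the generalized surface quasi-geostrophic (gSQG) equation in $\R^2$ is
\begin{equation}\label{gsqg}
\pa_t\theta+v\cdot\nabla\theta=0,\qquad v=(\pa_2\Psi,-\pa_1\Psi),\qquad \Psi=\frac1\al|x|^{-\al}*\theta .
\end{equation}
Here $\Psi=(-\Delta)^{-1+\al/2}\theta$ up to a positive factor, which we have absorbed into the unit of time. The case $\al=1$ is the SQG equation, and the limit $\al\to0$ is the 2-D Euler equation.

Let $\BH:=\{x_2>0\}$ and $y^*:=(y_1,-y_2)$. We call $\pa\BH$ the \emph{axis}. Given a bounded set $D\subset\BH$ with mirror image $D^*$, we take $\theta=\one_D-\one_{D^*}$, so that
\[
\Psi(x)=\int_DG(x,y)\,dy,\qquad G(x,y):=\frac1\al\big(|x-y|^{-\al}-|x-y^*|^{-\al}\big).
\]
This function is continuous and vanishes on the axis. A non-empty bounded open set $D\subset\BH$ is called a \emph{traveling pair} with speed $W\in\R$ if, for some $\gamma\in\R$,
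\begin{equation}\label{steady}
u:=\Psi-Wx_2\quad\text{equals }\gamma\text{ on }\pa D .
\end{equation}
For a patch bounded by one closed curve, this is the usual condition that the curve be a streamline in the frame moving with velocity $(W,0)$. If $\al\le1$, then $u\in H^1_{loc}$, and \eqref{steady} gives
\begin{equation}\label{weak}
\nabla\big[(u-\gamma)\one_D\big]=\one_D\nabla u
\end{equation}
without any regularity of $\pa D$. In that case $\theta(x_1-Wt,x_2)$ solves \eqref{gsqg} in the sense of distributions.

A traveling pair is called a \emph{Sadovskii patch} if $\overline D$ meets the axis, that is, if the two opposite patches touch. This forces $\gamma=0$. We ask for which $\al$ Sadovskii patches exist, and what they look like.

To describe the contact, we define for $0<\al<1$ and $0<\phi<\pi$
\begin{equation}\label{defI}
I(\phi):=\int_\phi^{\pi/2}(\sin t)^{\al-2}\,dt-b_\al,\qquad b_\al:=\frac{\al}{1-\al}\int_0^{\pi/2}(\sin t)^{\al}\,dt .
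\end{equation}
By Lemma \ref{lem:root}, the equation
\begin{equation}\label{angle}
I(\beta)=2^{1-\al}(\cos\beta)^{2-\al}I(2\beta)
\end{equation}
has exactly one root $\beta_\al$ in $(0,\frac\pi2)$.

\begin{thm}[Existence and shape of Sadovskii patches]\label{thm:main}
For every $0<\al<1$ there exists a Sadovskii patch. Moreover, every Sadovskii patch has $W>0$ and, after a horizontal translation, has the form
\[
D=\{x:\ |x_1|<\ell,\ 0<x_2<g(x_1)\}
\]
with $\ell>0$, where the following holds.
\begin{itemize}
\item[(i)] $g$ is even, $g\in C^1([-\ell,\ell])\cap C^\infty((-\ell,\ell))$, $g(\pm\ell)=0$, and $g'<0$ on $(0,\ell]$.
\item[(ii)] $g'(\pm\ell)=\mp\tan\beta_\al$.
\item[(iii)] $u>0$ in $D$, $u<0$ in $\BH\setminus\overline D$, and $\pa_2u<0$ in $\BH\setminus D$. On the graph of $g$, at distance $d\to0$ from an end-point, $|\nabla u|=(c_\al+o(1))\,d^{1-\al}$, where $c_\al>0$ depends only on $\al$.
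\end{itemize}
\end{thm}

\begin{rmk}
Lemma \ref{lem:root} also shows that $\beta_\al\to\frac\pi2$ as $\al\to0$, in agreement with the right angle of the Euler case, and that
\[
\beta_\al\sim2\sqrt{(1-\al)\ln2}\qquad\text{as }\al\to1 .
\]
\end{rmk}

The restriction $\al<1$ is necessary.

\begin{thm}[No contact for $\al\geq1$]\label{thm:non}
Let $1\le\al<2$, and let $D$ be a traveling pair. If $\al>1$, assume that $D$ has finite perimeter. Then $\gamma>0$, so $\overline D$ does not meet the axis. In particular, the SQG equation has no Sadovskii patch.
\end{thm}

When $\al=1$, dilating a traveling pair does not change its speed. It is therefore meaningful to ask which speeds occur.

\begin{thm}[The speeds of SQG pairs]\label{thm:sqg}
Let $\al=1$. A traveling pair with speed $W$ exists if and only if
\[
0<W<W_*:=4\ln2 .
\]
Along any sequence of traveling pairs whose speeds tend to $W_*$, the ratio of the horizontal diameter of $D$ to $\sup_Dx_2$ tends to infinity.
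\end{thm}

\begin{rmk}
With the normalization $\Psi=(-\Delta)^{-1/2}\theta$, the limiting speed is $\frac2\pi\ln2$. The pairs in Theorem \ref{thm:sqg} are bounded open sets satisfying \eqref{steady}, and we do not study the regularity of their boundaries. We make no claim about uniqueness or stability in any of the theorems.
\end{rmk}

\subsection{Historical background}
For the Euler equation, the touching pair was computed by Sadovskii \cite{Sad}. Pierrehumbert \cite{Pie} found it numerically at the end of the family of traveling pairs, and Saffman and Tanveer \cite{ST} identified its right-angled corners. Its existence was proved only recently, by Huang and Tong \cite{HT} with a fixed-point method and by Choi, Jeong and Sim \cite{CJS} with a variational one. Further results can be found in \cite{ACJSW,dPMW,Rig,Var}, and the global bifurcation of separated Euler pairs is studied in \cite{GH}. Huang, Tong and Zheng \cite{HTZ} developed the method of \cite{HT} to construct uniformly rotating Euler patches with 90-degree corners.

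The SQG equation has been studied intensively since the work of Constantin, Majda and Tabak \cite{CMT}, and patches for the family \eqref{gsqg} were considered in \cite{CFMR}. Odd configurations of patches that touch the axis are central in this subject: for small $\al$ they are the setting of the finite-time singularities of Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ}. Unbounded self-similar patches are studied in \cite{GP}.

Traveling gSQG patch pairs close to a pair of point vortices were constructed by Hmidi and Mateu \cite{HM} for $\al<1$, and by Cao, Qin, Zhan and Zou \cite{CQZZ1} for $1\le\al<2$. Variational constructions of traveling waves, in particular of smooth ones, are given in \cite{GS,CQZZ2,CQZZ3}. To our knowledge, it was not known for any $\al>0$ whether a touching pair of patches exists, and the range of speeds of SQG patch pairs had not been determined.

\subsection{Key ideas in the proof}
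The plan of the existence proof is taken from \cite{HTZ} and its predecessor \cite{HT}. If $D$ lies under the graph of an even function $g$ that is non-increasing on $[0,\infty)$, then the quotient $F=\Psi/x_2$ decreases in both $|x_1|$ and $x_2$. The level set of $F$ through a pinned point is then the graph of a function $\bfR(g)$ of the same kind. As in \cite{HTZ}, we truncate $\bfR$ between two barriers, apply the Schauder theorem in a class of monotone functions, and show that the truncation is inactive at the fixed point.

Three parts of the problem require other arguments.
\begin{enumerate}
\item The upper barrier has to detect the threshold $\al=1$. We pin the top of the patch instead of its corner, so that the quantity to be bounded is the length. A very long patch contains an almost flat layer. The horizontal force balance across this layer fails because $\frac2{3-\al}<1$. This is a flow-force argument in the spirit of \cite{BL}.
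\item In \cite{HTZ}, a term of size $r^2|\ln r|$ dominates near the corner and selects the right angle. For $\al>0$ there is no such term, and the angle is determined by a scale-invariant nonlocal problem. We show that blow-up limits are homogeneous, exclude cusps, and solve the problem for wedges explicitly. The homogeneity comes from a Weiss-type identity \cite{Wei} for the Caffarelli--Silvestre extension \cite{CS}; see \cite{AS} for a related use.
\item To treat arbitrary Sadovskii patches, we prove that each of them is a fixed point of $\bfR$ up to translation and dilation. This uses an infinitesimal form of continuous Steiner symmetrization, a tool applied to steady patches in \cite{GPSY}.
\end{enumerate}
We obtain the monotonicity of $F$ by viewing it as a Riesz potential in $\R^4$. This device is known from the study of Hill's vortex and of circular dipoles \cite{AF,Bur2,CQZZ2}. Theorem \ref{thm:non} follows from two anisotropic Pohozaev identities, as in the theory of solitary waves \cite{dBS}. The existence part of Theorem \ref{thm:sqg} follows the classical variational approach of \cite{Tur,Bur1}.

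\subsection{Organization of the paper}
Section \ref{sec:ref} introduces $F$ and $\bfR$. The fixed point is constructed in Section \ref{sec:ex}, and its regularity and contact angle are found in Section \ref{sec:reg}. Section \ref{sec:rig} treats general Sadovskii patches and completes the proof of Theorem \ref{thm:main}. Theorems \ref{thm:non} and \ref{thm:sqg} are proved in Section \ref{sec:non}. The calculations for wedges are in Appendix \ref{sec:app}.

\section{Reformulation of the Problem}\label{sec:ref}

\subsection{Integral representations}
For $0<\al<2$, $x\in\overline\BH$ and $y\in\BH$, direct integration gives $G(x,y)=x_2K(x,y)$, where
\begin{equation}\label{defK}
K(x,y):=y_2\int_{-1}^1\big((x_1-y_1)^2+x_2^2+y_2^2-2x_2y_2t\big)^{-1-\al/2}dt .
\end{equation}
Thus $K$ is positive and strictly decreasing in $|x_1-y_1|$. Jensen's inequality gives the first bound below, and the value of the integrand at $t=1$ gives the second:
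\begin{equation}\label{Kbound}
2y_2\big((x_1-y_1)^2+x_2^2+y_2^2\big)^{-1-\al/2}\le K(x,y)\le2y_2|x-y|^{-2-\al}.
\end{equation}
Let $\Psi_h(x_2):=\int_{\R\times(0,h)}G(x,y)\,dy$ be the stream function of a flat layer of thickness $h$. It is positive and bounded for $0<x_2\le h$.

\begin{lem}\label{lem:strip}
For $0<\al<2$ and $h>0$,
\[
\int_0^h\Psi_h(t)\,dt=\frac{2}{3-\al}\,h\Psi_h(h).
\]
If $\al=1$, then $\Psi_h(h)=W_*h$.
\end{lem}

\begin{proof}
The kernel $\mathcal G(t,s):=\int_\R G((0,t),(y_1,s))\,dy_1$ is symmetric and homogeneous of degree $1-\al$. By symmetry, $\int_0^h\Psi_h=2\int_0^h\Psi_t(t)\,dt$. By homogeneity, $\Psi_t(t)=t^{2-\al}\Psi_1(1)$. This proves the identity. If $\al=1$, then $\mathcal G(t,s)=2\ln\frac{t+s}{|t-s|}$ and $\int_0^1\mathcal G(1,s)\,ds=4\ln2$.
\end{proof}

We will use the following fact several times.
\begin{itemize}
\item[(S)] If $k$ is even, continuous and strictly decreasing on $[0,\infty)$, then so is $k*\one_{(-a,a)}$ for every $a>0$.
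\end{itemize}
Indeed, the derivative of the convolution is $k(t+a)-k(t-a)$, which is negative for $t>0$.

From here to the end of Section \ref{sec:rig}, and in the appendix, we assume
\[
0<\al<1,\qquad \s:=1-\al,\qquad p:=2-\al .
\]
The gradient of $|x|^{-\al}$ is locally integrable, and its Hessian is integrable at infinity. Since $|\theta|\le1$, it follows that
\begin{equation}\label{holder}
|\nabla\Psi(x)-\nabla\Psi(x')|\le C|x-x'|^{\s},
\end{equation}
where $C$ depends only on $\al$.

\subsection{The quotient $F$ and its monotonicity}
Define on $\overline\BH$
\[
F(x):=\int_DK(x,y)\,dy=\int_0^1\pa_2\Psi(x_1,tx_2)\,dt .
\]
Then $F=\Psi/x_2$ in $\BH$, where it is $C^1$. By \eqref{holder}, $F$ is H\"older continuous on $\overline\BH$ with a constant independent of $D$. If $|D|>0$, then $F$ is positive, and it tends to zero at infinity.

Write points of $\R^4$ as $Y=(Y_1,Y')$ with $Y'\in\R^3$, and put
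\[
\CD:=\{Y:\ (Y_1,|Y'|)\in D\},\qquad \rho(Y):=\frac{\one_\CD(Y)}{2\pi|Y'|},\qquad \Phi(Y):=|Y|^{-2-\al}.
\]
In spherical coordinates for $Y'$, formula \eqref{defK} becomes $F(X_1,|X'|)=(\Phi*\rho)(X)$. We denote this function on $\R^4$ by $F$ as well. The density $\rho$ is integrable, and it is bounded near any point with $X'\ne0$. Also, $\nabla\Phi\in L^1_{loc}(\R^4)$ because $\al<1$. Hence
\begin{equation}\label{dF}
\nabla F(X)=\int_{\R^4}\nabla\Phi(X-Y)\rho(Y)\,dY\qquad\text{if }X'\neq0 .
\end{equation}

We call a bounded set $D\subset\BH$ of positive measure \emph{monotone} if, for $i=1$ and $i=2$, almost every line parallel to $e_i$ meets $\CD$ in an interval centered at $Y_i=0$, possibly empty.

\begin{prop}\label{prop:mono}
Let $D$ be monotone. For every $x_2\ge0$, the function $F(\cdot,x_2)$ is even and strictly decreasing on $[0,\infty)$. Moreover, $\pa_2F<0$ in $\BH$ and $\pa_1F<0$ in $\BH\cap\{x_1>0\}$.
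\end{prop}

\begin{proof}
The first claim follows by applying (S) to $K$ on each horizontal section of $D$. It uses only the condition for $i=1$.

Next let $X=(x_1,x_2,0,0)$ with $x_2>0$, and let $i\in\{1,2\}$ be such that $X_i>0$. Denote by $\tilde Y$ the reflection of $Y$ in the hyperplane $Y_i=X_i$. By \eqref{dF},
\[
\pa_iF(X)=-(2+\al)\int_{\{Y_i<X_i\}}\frac{X_i-Y_i}{|X-Y|^{4+\al}}\big(\rho(Y)-\rho(\tilde Y)\big)\,dY .
\]
In this integral $|\tilde Y_i|>|Y_i|$, so $\rho(Y)\ge\rho(\tilde Y)$ almost everywhere. If equality held almost everywhere, $\rho$ would be symmetric about two parallel hyperplanes, and hence periodic. This is impossible for a non-zero function with bounded support.
\end{proof}

\subsection{The fixed-point problem}
For $g:\R\to[0,\infty)$, let $D(g):=\{x:0<x_2<g(x_1)\}$.

\begin{lem}\label{lem:level}
Let $D$ be monotone and $0<W<F(0,0)$. Then $\{x\in\BH:F(x)>W\}=D(\tilde g)$, where $\tilde g$ is even and continuous, with support $[-\ell,\ell]$ for some $\ell>0$. It satisfies $F(t,\tilde g(t))=W$ for $|t|\le\ell$, it is $C^1$ in $(-\ell,\ell)$, and $\tilde g'<0$ in $(0,\ell)$.
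\end{lem}

\begin{proof}
By Proposition \ref{prop:mono}, there is a unique $\ell>0$ with $F(\ell,0)=W$. For $|t|\le\ell$ the equation $F(t,\cdot)=W$ has a unique root $\tilde g(t)\ge0$, while for $|t|>\ell$ we have $F(t,\cdot)<W$ and set $\tilde g(t)=0$. The roots are bounded and unique, so they depend continuously on $t$. The remaining claims follow from the implicit function theorem.
\end{proof}

Let $\BM$ be the set of even functions $g:\R\to[0,1]$ with bounded support that are non-increasing on $[0,\infty)$ and not almost everywhere zero. For $g\in\BM$ the set $D(g)$ is monotone. We denote its quotient by $F(\cdot\,;g)$, and define $\bfR(g)$ by
\[
W(g):=F(0,1;g),\qquad D(\bfR(g))=\{x\in\BH:\ F(x;g)>W(g)\}.
\]
By Lemma \ref{lem:level}, $\bfR(g)\in\BM$ and $\bfR(g)(0)=1$. We write $[-\ell(g),\ell(g)]$ for the support of $\bfR(g)$.

If $\bfR(g)=g$, then $\Psi-W(g)x_2=x_2(F-W(g))$ vanishes on $\pa D(g)$. Thus \emph{every fixed point of $\bfR$ gives a Sadovskii patch}.

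\section{Existence of the Fixed Point}\label{sec:ex}

\subsection{Barriers}
The lower barrier is a small rectangle, and it is tested at one point only.

\begin{prop}\label{prop:lower}
There is $\delta\in(0,\frac12)$, depending only on $\al$, with the following property. If $g\in\BM$ satisfies $g\ge\delta$ on $[-\delta,\delta]$ and $g\le\delta$ elsewhere, then $\bfR(g)(\delta)>\delta$.
\end{prop}

\begin{proof}
Integrating the lower bound in \eqref{Kbound} over $(0,\delta)^2$ gives
\[
F(\delta,\delta;g)\ge3^{-1-\al/2}\delta^{\s}.
\]
On the other hand, $D(g)$ lies in the union of $[-\delta,\delta]\times(0,1)$ and $\R\times(0,\delta)$. On the first set we use $K((0,1),y)\le\frac1\al(1-y_2)^{-\al}$, and on the second we use the upper bound in \eqref{Kbound}. This gives
\[
W(g)\le\frac{2\delta}{\al\s}+\delta^2\int_\R\Big(t^2+\frac14\Big)^{-1-\al/2}dt .
\]
Since $\s<1$, we have $F(\delta,\delta;g)>W(g)$ when $\delta$ is small.
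\end{proof}

We fix this $\delta$. The upper barrier is a long rectangle.

\begin{prop}\label{prop:upper}
There is $L>1$ with the following property. If $g\in\BM$ satisfies $g\ge\delta\one_{[-\delta,\delta]}$ and $g=\one_{[-L,L]}\bfR(g)$, then $\ell(g)\le L$.
\end{prop}

\begin{proof}
Suppose not. Then for each $n\ge1$ there is a function $g_n$ that satisfies the hypotheses with $L=2n^2$ and has $\ell(g_n)>2n^2$. Let $D_n$, $\Psi_n$, $F_n$ and $W_n$ be the associated objects. We have
\[
F_n\ge W_n\ \text{ on }\overline{D_n},\qquad F_n(t,g_n(t))=W_n\ \text{ for }0\le t\le2n^2,
\]
and $0<W(\delta\one_{[-\delta,\delta]})\le W_n\le\Psi_1(1)$.

\emph{Step 1: a flat layer.} Divide $[0,2n^2]$ into $n$ intervals of equal length. On one of them, say $[t_n-n,t_n+n]$, the monotone function $g_n$ varies by at most $1/n$. Along a subsequence, $h_n:=g_n(t_n)\to h\in[0,1]$ and $W_n\to W>0$. The indicator functions of $D_n-(t_n,0)$ converge almost everywhere to that of $\R\times(0,h)$.

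For each $x\in\overline\BH$, the function $K(x,\cdot)$ is integrable on $\R\times(0,1)$. By the uniform H\"older continuity of $F_n$ and dominated convergence,
\[
W=\lim_{n\to\infty}F_n(t_n,h_n)=\lim_{n\to\infty}F_n(t_n,h)=\int_{\R\times(0,h)}K((0,h),y)\,dy .
\]
Hence $h>0$ and $Wh=\Psi_h(h)$.

\emph{Step 2: the force balance.} Let $D_n^\pm:=D_n\cap\{\pm(x_1-t_n)>0\}$, with stream functions $\Psi_n^\pm$. The kernel $\pa_{x_1}G(x,y)$ is integrable on $D_n^+\times D_n^+$, and it changes sign when $x$ and $y$ are exchanged. Therefore
\[
\int_{D_n^+}\pa_1\Psi_n^+\,dx=0 .
\]
For $0<s<h_n$, the section of $D_n^+$ at height $s$ is an interval with end-points $t_n$ and $a_n(s)$. We integrate over these sections and use $\Psi_n\ge W_nx_2$ on $\overline{D_n}$ to get
\begin{equation}\label{force}
\int_0^{h_n}\Psi_n^+(t_n,s)\,ds=\int_0^{h_n}\Psi_n^+(a_n(s),s)\,ds\ge\frac{W_nh_n^2}2-\int_0^{h_n}\Psi_n^-(a_n(s),s)\,ds .
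\end{equation}
All integrands are bounded by $\sup_{(0,1]}\Psi_1$. Fix $0<s<h$. Then $\Psi_n^+(t_n,s)\to\frac12\Psi_h(s)$. Also $a_n(s)\ge t_n+n$ for large $n$, so $\Psi_n^-(a_n(s),s)\to0$ by \eqref{Kbound}. In the limit, \eqref{force} becomes
\[
\int_0^h\Psi_h(s)\,ds\ge Wh^2=h\Psi_h(h).
\]
This contradicts Lemma \ref{lem:strip}, because $\al<1$.
\end{proof}

\subsection{Construction of the fixed point}

\begin{prop}\label{prop:fixed}
The map $\bfR$ has a fixed point in $\BM$.
\end{prop}

\begin{proof}
Let $\BW\subset L^1(\R)$ consist of the classes of those $g\in\BM$ that satisfy $\delta\one_{[-\delta,\delta]}\le g\le\one_{[-L,L]}$. This set is convex, and it is compact by Helly's selection theorem. The truncated map
\[
\hat\bfR(g):=\one_{[-L,L]}\max\big\{\bfR(g),\,\delta\one_{[-\delta,\delta]}\big\}
\]
sends $\BW$ into itself.

Suppose that $g_n\to g$ in $\BW$. Since $K(x,\cdot)$ is locally integrable, $F(x;g_n)\to F(x;g)$ for every $x$, and in particular $W(g_n)\to W(g)$. So the indicator functions of $D(\bfR(g_n))$ converge to that of $D(\bfR(g))$ outside the null set $\{F(\cdot\,;g)=W(g)\}$. Integrating over $[-L,L]\times(0,1)$ shows that $\hat\bfR$ is continuous.

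The Schauder theorem gives a fixed point $g$ of $\hat\bfR$. We choose the representative for which $g=\hat\bfR(g)$ everywhere. If $\bfR(g)(\delta)\le\delta$, then $g\le\delta$ outside $[-\delta,\delta]$, and Proposition \ref{prop:lower} gives a contradiction. Hence $\bfR(g)>\delta$ on $[-\delta,\delta]$, and $g=\one_{[-L,L]}\bfR(g)$. By Proposition \ref{prop:upper}, $g=\bfR(g)$.
\end{proof}

\section{Regularity of the Fixed Point}\label{sec:reg}

In this section $g$ is any fixed point of $\bfR$, and we write $D=D(g)$, $\ell=\ell(g)$ and $W=W(g)$. By Lemma \ref{lem:level}, $g\in C^1((-\ell,\ell))$. On the graph of $g$ over $(-\ell,\ell)$,
\begin{equation}\label{graph}
\pa_1u+g'\pa_2u=0,\qquad \pa_2u=x_2\pa_2F<0 .
\end{equation}

\subsection{Interior regularity}

\begin{prop}\label{prop:smooth}
$g\in C^\infty((-\ell,\ell))$.
\end{prop}

\begin{proof}
Let $w:=g'$. We assume that $w\in W^{n,\infty}_{loc}$, which is true for $n=0$, and prove that $w\in W^{n+1,\infty}_{loc}$. Fix $0<r_0<r_1<r_2<\ell$. The constants $C$ and $N$ below may depend on $\al$, $n$, $g$ and the $r_j$, but not on $\e$, $\eta$ or $r$.

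Take a smooth function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For small $\e>0$, put
\[
k_\e(x):=\frac1\al\chi(|x|/\e)|x|^{-\al},\qquad H_\e:=u-k_\e*\theta .
\]
Then $H_\e$ is smooth, and each of its derivatives is bounded by a multiple of a power of $1/\e$. For $|s|\le r_2$, the disk of radius $\e$ about $(s,g(s))$ does not meet the axis. Hence
\begin{equation}\label{near}
\nabla(k_\e*\theta)(s,g(s))=\int_{-\e}^\e k_\e\big(t,g(s+t)-g(s)\big)\,\big(w(s+t),-1\big)\,dt=O(\e^\s).
\end{equation}
Write $g(s+t)-g(s)=tQ$ with $Q=Q(s,t):=\int_0^1w(s+\tau t)\,d\tau$. Then $k_\e(t,tQ)=|t|^{-\al}\Lambda(t/\e,Q)$, where
\[
\Lambda(\zeta,Q):=\frac1\al\,\chi\big(|\zeta|\sqrt{1+Q^2}\big)(1+Q^2)^{-\al/2}.
\]
Each $Q$-derivative of $\Lambda$ is bounded uniformly for $|\zeta|\le1$. Substituting \eqref{near} into \eqref{graph}, we find that $w=A_\e+B_\e T_\e$ on $[-r_2,r_2]$. Here $A_\e:=-\pa_1H_\e/\pa_2H_\e$ and $B_\e:=-1/\pa_2H_\e$ are evaluated at $(s,g(s))$, and
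\[
T_\e(s):=\int_{-\e}^\e|t|^{-\al}\Lambda\big(t/\e,Q(s,t)\big)\big(w(s+t)-w(s)\big)\,dt .
\]
By \eqref{graph} and \eqref{near}, $|B_\e|\le C$. Since $g\in W^{n+1,\infty}_{loc}$, the $W^{n+1,\infty}$ norms of $A_\e$ and $B_\e$ are at most $C\e^{-N}$.

For $0<\eta<r_2-r_1$, let $\Delta_\eta$ be the difference quotient with step $\eta$. For $r\le r_1$, let
\[
m(r):=\|\Delta_\eta w^{(n)}\|_{L^\infty(-r,r)}\le C/\eta .
\]
The chain and product rules give $\|T_\e\|_{W^{n,\infty}(-r_2,r_2)}\le C$ and, for $r+\e\le r_1$,
\[
\|\Delta_\eta T_\e^{(n)}\|_{L^\infty(-r,r)}\le C\e^\s\big(1+m(r+\e)\big).
\]
In $\Delta_\eta(B_\e T_\e)^{(n)}$, every term other than $B_\e\Delta_\eta T_\e^{(n)}$ is at most $C\e^{-N}$. Therefore
\[
m(r)\le C\e^{-N}+C\e^\s m(r+\e).
\]
Choose a small $\e_0\le\frac12(r_1-r_0)$ with $C\e_0^\s\le2^{-N-1}$, and iterate this inequality from $r=r_0$ with $\e=2^{-j}\e_0$, $j\geq0$. The remainder tends to zero because $m(r_1)<\infty$. We obtain $m(r_0)\le2C\e_0^{-N}$ uniformly in $\eta$, so $w\in W^{n+1,\infty}(-r_0,r_0)$.
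\end{proof}

\subsection{Behavior at the end-points}
In this subsection we move the origin to the left end-point. Thus $D=D(f)$ with $f(t):=g(t-\ell)$, the function $f$ increases on $[0,\ell]$, and $F(0)=W$. Since $\Psi$ vanishes on the axis, $u(0)=0$ and $\nabla u(0)=0$. So $u$ is the remainder of the first-order Taylor expansion of $\Psi$ at $0$, and
\begin{equation}\label{blow}
u_r(x):=r^{-p}u(rx)=\int_{\R^2}\Gamma(x,y)\theta(ry)\,dy,\qquad
\Gamma(x,y):=\frac{|x-y|^{-\al}-|y|^{-\al}}\al-\frac{x\cdot y}{|y|^{2+\al}} .
\end{equation}
Both $\Gamma(x,\cdot)$ and $\nabla_x\Gamma(x,\cdot)$ are integrable on $\R^2$. By \eqref{holder}, the family $\{u_r\}$ is precompact in $C^1_{loc}(\R^2)$.

\begin{lem}\label{lem:homog}
If $r_n\to0$ and $u_{r_n}\to u_\infty$ locally uniformly, then $u_\infty$ is homogeneous of degree $p$.
\end{lem}

\begin{proof}
For $Z=(x,z)\in\R^2\times[0,\infty)$, let
\[
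U(Z):=\frac1\al\int_{\R^2}\big(|x-y|^2+z^2\big)^{-\al/2}\theta(y)\,dy-Wx_2 .
\]
Then $U(x,0)=u(x)$, and $\operatorname{div}(z^{-\s}\nabla U)=0$ for $z>0$. Moreover,
\[
-z^{-\s}\pa_zU=\int_{\R^2}z^\al\big(|x-y|^2+z^2\big)^{-1-\al/2}\theta(y)\,dy .
\]
The kernel here has integral $\kappa:=2\pi/\al$ and concentrates as $z\to0$. So this quantity is bounded by $\kappa$, and it tends to $\kappa\theta(x_0)$ as $Z\to(x_0,0)$ whenever $x_0\notin\pa D\cup\pa D^*$. As in \eqref{holder}, $\nabla_xU$ is H\"older continuous with exponent $\s$ on $\{z\geq0\}$. Hence $U$ is $C^1$ up to $z=0$, with $|\nabla U|\le C|Z|^\s$ and $|U|\le C|Z|^p$.

Write $Z=e^\tau\omega$, with $\omega$ in the upper unit hemisphere $S$, and let $V(\tau,\omega):=e^{-p\tau}U(Z)$. Then $V$ and its first derivatives are bounded, and
\[
V_{\tau\tau}+(4-\al)V_\tau+2pV+\omega_3^\s\operatorname{div}_S\big(\omega_3^{-\s}\nabla_SV\big)=0 .
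\]
Multiply by $\omega_3^{-\s}V_\tau$ and integrate over $(\tau_0,0)\times S_\e$, where $S_\e:=S\cap\{\omega_3>\e\}$. With $\nu$ the outer conormal of $S_\e$, we get
\begin{align*}
(4-\al)\int_{\tau_0}^0\!\int_{S_\e}\omega_3^{-\s}V_\tau^2
={}&\frac12\bigg[\int_{S_\e}\omega_3^{-\s}\big(|\nabla_SV|^2-V_\tau^2-2pV^2\big)\bigg]_{\tau_0}^0\\
&-\int_{\tau_0}^0\!\int_{\pa S_\e}\omega_3^{-\s}\pa_\nu V\,V_\tau .
\end{align*}
The first term on the right is bounded uniformly in $\e$ and $\tau_0$, since $\s<1$. On $\pa S_\e$,
\[
\omega_3^{-\s}\pa_\nu V=-\sqrt{1-\e^2}\,z^{-\s}\pa_zU+O(\e^\al).
\]
As $\e\to0$, the last term therefore tends to $-\kappa\int_{\tau_0}^0\int_{\pa S}\theta V_\tau$. By \eqref{weak} and its mirror image, $\theta V_\tau=\pa_\tau(\theta V)$. So this limit equals $-\kappa\big[\int_{\pa S}\theta V\big]_{\tau_0}^0$, which is also bounded. We conclude that
\[
\int_{-\infty}^0\int_S\omega_3^{-\s}V_\tau^2<\infty .
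\]
Along a subsequence, $V(\tau+\ln r_n,\omega)$ converges locally uniformly on $\R\times\overline S$. By the last bound, the limit does not depend on $\tau$. Restricting it to $\pa S$ proves the lemma.
\end{proof}

The next lemma excludes a cusp.

\begin{lem}\label{lem:cusp}
$\limsup_{t\to0^+}f(t)/t>0$.
\end{lem}

\begin{proof}
Suppose that $f(s)\le\e s$ on $(0,t]$, where $\e<1$ and $t<\ell/2$. Let $h:=f(t)$ and $x:=(t,h)$. Then
\begin{equation}\label{zero}
0=F(x)-F(0)=\int_D\big(K(x,y)-K(0,y)\big)\,dy,\qquad K(0,y)=2y_2|y|^{-2-\al}.
\end{equation}
If $y_1\ge t$, then $(t-y_1)^2+h^2\le y_1^2$, so the integrand is non-negative by \eqref{Kbound}. This part of $D$ contains the square $(t,t+h)\times(0,h)$, which by \eqref{Kbound} contributes at least
\[
h^3\big((3h^2)^{-1-\al/2}-t^{-2-\al}\big)\ge\big(3^{-1-\al/2}-\e^{2+\al}\big)h^\s .
\]
The part of $D$ where $y_1<t$ contributes at least
\[
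-\int_0^tf(s)^2s^{-2-\al}ds\ge-\int_0^\infty\min\{\e s,h\}^2s^{-2-\al}ds=-\Big(\frac1\s+\frac1{1+\al}\Big)\e^{1+\al}h^\s .
\]
For small $\e$ the sum is positive, which contradicts \eqref{zero}.
\end{proof}

\begin{prop}\label{prop:angle}
As $t\to0^+$, both $f(t)/t$ and $f'(t)$ tend to $\tan\beta_\al$. Moreover, $t^{-\s}\nabla u(t,f(t))$ tends to a non-zero vector that depends only on $\al$.
\end{prop}

\begin{proof}
Let $r_n\to0$. Along a subsequence, $u_{r_n}\to u_\infty$ in $C^1_{loc}$, and by Helly's theorem $f(r_nt)/r_n$ converges for every $t>0$ to a non-decreasing function $f_\infty(t)\in[0,\infty]$. Let
\[
D_\infty:=\{x:\ x_1>0,\ 0<x_2<f_\infty(x_1)\},\qquad \theta_\infty:=\one_{D_\infty}-\one_{D_\infty^*}.
\]
Then $\theta(r_n\cdot)\to\theta_\infty$ almost everywhere, so $u_\infty=\int\Gamma(\cdot,y)\theta_\infty(y)\,dy$ by \eqref{blow}. Also, $u_\infty\ge0$ almost everywhere in $D_\infty$, and $u_\infty\le0$ almost everywhere in $\BH\setminus D_\infty$.

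Suppose that $f_\infty\not\equiv0$. The non-empty horizontal sections of $D_\infty$ are half-lines. Let $a(s)$ be the left end-point of the section at height $s$. Since
\[
\pa_{x_1}\Gamma(x,y)-\pa_{x_1}\Gamma(x,y^*)=\pa_{x_1}G(x,y)=-\pa_{y_1}G(x,y),
\]
we have
\begin{equation}\label{pos}
\pa_1u_\infty(x)=\int_0^{\sup f_\infty}G\big(x,(a(s),s)\big)\,ds>0\qquad\text{in }\BH .
\end{equation}
Hence $D_\infty$ agrees up to a null set with $\{u_\infty>0\}\cap\BH$. By \eqref{pos} and Lemma \ref{lem:homog}, the latter set is a sector $\{0<\arg x<\beta\}$. Here $0<\beta\le\frac\pi2$, and $u_\infty$ vanishes on the ray $\arg x=\beta$. Lemmas \ref{lem:wedge} and \ref{lem:root} give $\beta=\beta_\al$. As $f_\infty$ is monotone, $f_\infty(t)=t\tan\beta_\al$ for every $t>0$.

Thus the only possible limit points of $f(r)/r$ as $r\to0^+$ are $0$ and $\tan\beta_\al$. This function is continuous, so it converges to one of them, and Lemma \ref{lem:cusp} excludes $0$. It follows that the whole family $u_r$ converges in $C^1_{loc}$ to the function $u_\infty$ generated by the sector of angle $\beta_\al$. In particular,
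\[
t^{-\s}\nabla u(t,f(t))=\nabla u_t\big(1,f(t)/t\big)\to\nabla u_\infty(1,\tan\beta_\al).
\]
This vector is non-zero by \eqref{pos}, and it is orthogonal to $(1,\tan\beta_\al)$. Now \eqref{graph} gives $f'(t)\to\tan\beta_\al$.
\end{proof}

\section{The Shape of a General Sadovskii Patch}\label{sec:rig}

\begin{prop}\label{prop:rigid}
After a horizontal translation and a dilation, every Sadovskii patch equals $D(g)$ for a fixed point $g$ of $\bfR$, and its speed is $W(g)$.
\end{prop}

\begin{proof}
Let $D$ be a Sadovskii patch. Then $F=W$ at every point $X\in\pa\CD$ with $X'\ne0$. Put
\[
\CD_R:=\CD\cap\{|Y'|<R\},\qquad d\mu(R):=\frac{dR}{2\pi R^2},\qquad\text{so that}\quad\rho=\int_0^\infty\one_{\CD_R}\,d\mu(R).
\]
Fix $i\in\{1,2\}$. By a \emph{chord} of the open set $\CD_R$ we mean a maximal segment in it that is parallel to $e_i$. For $X\in\CD_R$, let $c_R(X)$ be the $i$-th coordinate of the midpoint of the chord through $X$. Define
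\[
\mathcal I_i:=\int_0^\infty\int_{\CD_R}c_R(X)\,\pa_iF(X)\,dX\,d\mu(R).
\]

\emph{Step 1: the sign of $\mathcal I_i$.} The function $c_R$ is bounded, $\rho\in L^2(\R^4)$ has bounded support, and $\nabla\Phi\in L^1_{loc}$. So the integrals below converge absolutely, by Young's inequality. Since $\pa_i\Phi$ is odd, \eqref{dF} gives
\[
\mathcal I_i=\frac12\iint\int_{\CD_R}\int_{\CD_{R'}}\big(c_R(X)-c_{R'}(Y)\big)\pa_i\Phi(X-Y)\,dY\,dX\,d\mu(R')\,d\mu(R).
\]
Consider two chords with midpoint coordinates $c,c'$ and half-lengths $a,a'$, on lines at distance $d>0$. The integral of $\pa_i\Phi(X-Y)$ over these two chords is
\[
k(c-c'+a)-k(c-c'-a),\qquad k:=(t^2+d^2)^{-1-\al/2}*\one_{(-a',a')} .
\]
By (S), it has the sign of $c'-c$, and it vanishes only if $c=c'$. Hence $\mathcal I_i\le0$. If equality holds, then $c_R(X)$ is almost everywhere equal to one constant.

\emph{Step 2: the case $i=1$.} Both ends of every chord lie on $\pa\CD$ and have $X'\neq0$. So the integral of $\pa_1F$ over each chord is zero, and $\mathcal I_1=0$. We apply Step 1 and take $R>\sup_Dx_2$. After a translation, almost every horizontal section of $D$ is then a centered interval. By (S), $F$ decreases in $|x_1|$. Therefore $F\ge W$ almost everywhere in $D$, and by continuity on $\overline D$.

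\emph{Step 3: the case $i=2$.} Almost every line parallel to $e_2$ avoids $\{X'=0\}$. The cylinder $\{|X'|<R\}$ meets such a line in a centered interval. If a chord on this line has $c>0$, its left end lies inside the cylinder, and hence on $\pa\CD$. So $F=W$ at the left end, while $F\ge W$ at the right end by Step 2. Thus $c\int\pa_2F\ge0$ on this chord, and the same holds if $c<0$. It follows that $\mathcal I_2\ge0$. By Step 1 the midpoint coordinates are almost everywhere constant, and the constant is zero because $\CD$ is symmetric in $X_2$.

We have shown that $D$ is monotone. Evaluating $F$ at a point of $\pa D\cap\BH$ gives $0<W<F(0,0)$. Since $D$ is open, $F\ge W$ on $D$ and $\pa_2F<0$, we have $D\subset\{F>W\}\cap\BH$. The latter set is connected by Lemma \ref{lem:level}, and it does not meet $\pa D$. So it equals $D$. A dilation by $\lambda$ maps Sadovskii patches to Sadovskii patches and multiplies the speed by $\lambda^\s$. We may thus normalize the height to $1$, which gives a fixed point of $\bfR$.
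\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence follows from Proposition \ref{prop:fixed}. By Proposition \ref{prop:rigid}, it suffices to prove the other claims for fixed points of $\bfR$. Statements (i) and (ii), and the asymptotics in (iii), follow from Lemma \ref{lem:level} and Propositions \ref{prop:smooth} and \ref{prop:angle}. The signs in (iii) follow from $u=x_2(F-W)$, $\pa_2u=F-W+x_2\pa_2F$ and Proposition \ref{prop:mono}.
\end{proof}

\section{Traveling Pairs for \texorpdfstring{$\al\ge1$}{alpha >= 1}}\label{sec:non}

\subsection{A formula for the flux constant}
Let $0<\al<2$. The energy and the impulse of $D$ are
\[
E(D):=\frac12\int_D\Psi\,dx=C_\al\int_{\R^2}|\xi|^{\al-2}|\hat\theta(\xi)|^2d\xi,\qquad P(D):=\int_Dx_2\,dx,
\]
where $C_\al>0$. We split $E=E_1+E_2$, with
\[
E_i:=C_\al\int_{\R^2}\xi_i^2|\xi|^{\al-4}|\hat\theta(\xi)|^2d\xi>0 .
\]

\begin{prop}\label{prop:poh}
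Let $D$ be a traveling pair. If $\al>1$, assume that $D$ has finite perimeter. Then
\begin{equation}\label{poh}
\gamma|D|=(\al-1)E+3(2-\al)E_1 .
\end{equation}
\end{prop}

\begin{proof}
Fix $i\in\{1,2\}$. Let $T$ multiply the $i$-th coordinate by $\lambda$, and put $D_\lambda:=TD$ and $\e:=|\lambda-1|$. We claim that
\[
j(\lambda):=E(D_\lambda)-WP(D_\lambda)-\gamma|D_\lambda|
\]
satisfies $j'(1)=0$.

Let $\Psi^\lambda$ be the stream function of $D_\lambda$, and let $u^\lambda:=\Psi^\lambda-Wx_2$. Since $G$ is symmetric,
\[
j(\lambda)-j(1)=\int\Big(\frac{u+u^\lambda}2-\gamma\Big)(\one_{D_\lambda}-\one_D)\,dx .
\]
From $\Psi^\lambda(Tx)=\frac\lambda\al\int|T(x-y)|^{-\al}\theta(y)\,dy$ we get $u^\lambda(x)=u(T^{-1}x)+O(\e)$ on bounded sets. Let $\Omega_\lambda(x)$ be the oscillation of $u$ on the segment from $x$ to $T^{-1}x$. If $x\in D_\lambda\triangle D$, this segment meets $\pa D$, where $u=\gamma$. Hence
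\begin{equation}\label{jest}
|j(\lambda)-j(1)|\le\int_{D_\lambda\triangle D}(\Omega_\lambda+C\e)\,dx .
\end{equation}
If $D$ has finite perimeter, then $|D_\lambda\triangle D|\le C\e$, and $\Omega_\lambda\to0$ locally uniformly. If $\al\le1$, then $u\in H^1_{loc}$, and almost everywhere on bounded sets
\[
\Omega_\lambda(x)\le\int_{-C\e}^{C\e}|\pa_iu(x+te_i)|\,dt .
\]
So $\Omega_\lambda=O(\e)$ in $L^2_{loc}$, while $|D_\lambda\triangle D|\to0$. In both cases the right-hand side of \eqref{jest} is $o(\e)$, which proves the claim.

A change of variables gives $E(D_\lambda)=C_\al\lambda\int|T^{-1}\xi|^{\al-2}|\hat\theta|^2d\xi$. Therefore $j'(1)=0$ reads
\[
E+(2-\al)E_1=WP+\gamma|D|\quad(i=1),\qquad E+(2-\al)E_2=2WP+\gamma|D|\quad(i=2).
\]
Subtracting the second identity from twice the first gives \eqref{poh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}]
For $\al\ge1$, \eqref{poh} gives $\gamma>0$. A point of $\overline D$ on the axis would belong to $\pa D$ and would have $u=0$, contrary to \eqref{steady}.
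\end{proof}

\subsection{The range of speeds for the SQG equation}

\begin{proof}[Proof of Theorem \ref{thm:sqg}]
\emph{Step 1: necessity.} Let $D$ be a traveling pair. By Theorem \ref{thm:non}, $\gamma>0$ and $\overline D\subset\BH$. By \eqref{weak}, $\int_D\pa_2u=0$. Also $\int_D\pa_2(|x|^{-1}*\one_D)=0$, because the Riesz transform is skew-adjoint. Thus
\[
W|D|=\int_D\pa_2\Psi\,dx=\int_D\int_D\frac{x_2+y_2}{|x-y^*|^3}\,dy\,dx>0 .
\]
Let $h:=\sup_Dx_2$, and let $\Lambda h$ be the horizontal diameter of $D$. At a point $x\in\pa D$ with $x_2=h$, Lemma \ref{lem:strip} and scaling give
\[
Wh<\Psi(x)\le\big(W_*-\varphi(\Lambda)\big)h,\qquad \varphi(\Lambda):=\int_{\{|y_1|>\Lambda,\ 0<y_2<1\}}G((0,1),y)\,dy .
\]
The function $\varphi$ is positive and decreasing. Hence $W<W_*$, and $\Lambda\to\infty$ if $W\to W_*$.

\emph{Step 2: a maximization problem.} Let $0<W<W_*$. Call $\vartheta:\BH\to[0,1]$ admissible if $m(\vartheta):=\int\vartheta$ and $P(\vartheta):=\int x_2\vartheta$ are finite. Put
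\[
\Psi_\vartheta:=\int_\BH G(\cdot,y)\vartheta(y)\,dy,\qquad E(\vartheta):=\frac12\int_\BH\vartheta\Psi_\vartheta,\qquad J:=E-WP .
\]
The function $\Psi_\vartheta$ is continuous. Comparison with a disk of area $m(\vartheta)$ gives
\begin{equation}\label{disk}
0\le\Psi_\vartheta\le2\sqrt{\pi m(\vartheta)}\qquad\text{in }\BH.
\end{equation}
For the indicator function of $(-R,R)\times(0,1)$, Lemma \ref{lem:strip} gives $J/(2R)\to\frac12(W_*-W)>0$ as $R\to\infty$. A dilation by $\lambda$ multiplies $J$ by $\lambda^3$ and $m$ by $\lambda^2$. Hence $J_*:=\sup\{J(\vartheta):m(\vartheta)\le1\}$ is positive and finite, and
\begin{equation}\label{sharp}
J(\vartheta)\le J_*\,m(\vartheta)^{3/2}\qquad\text{for every admissible }\vartheta .
\end{equation}

Take a maximizing sequence $\vartheta_n$ with $J(\vartheta_n)>0$. Then $P(\vartheta_n)\le\sqrt\pi/W$. By the one-dimensional Riesz rearrangement inequality, we may assume that $\vartheta_n$ is even and non-increasing in $|x_1|$, so that $\int\vartheta_n(x_1,x_2)\,dx_2\le1/(2|x_1|)$. If $|x_1|\geq R\ge4$, the mass of $\vartheta_n$ in $\{|y_1-x_1|<\sqrt R\}$ is then at most $2R^{-1/2}$. We apply \eqref{disk} to this part and use $G\le R^{-1/2}$ on the rest. This gives
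\begin{equation}\label{tail}
\Psi_{\vartheta_n}(x)\le CR^{-1/4}\qquad\text{for }|x_1|\ge R .
\end{equation}
The mass of $\vartheta_n$ in $\{x_2>R\}$ is at most $C/R$. With $Q_R:=(-R,R)\times(0,R)$, we obtain
\[
E(\vartheta_n)-E(\vartheta_n\one_{Q_R})\le\int_{\BH\setminus Q_R}\vartheta_n\Psi_{\vartheta_n}\le CR^{-1/4}.
\]
Let $\vartheta$ be a weak-$*$ limit of a subsequence. Since $G\in L^1(Q_R\times Q_R)$, we have $E(\vartheta_n\one_{Q_R})\to E(\vartheta\one_{Q_R})$, and therefore $\limsup E(\vartheta_n)\le E(\vartheta)$. Both $m$ and $P$ are lower semi-continuous. So $J(\vartheta)=J_*$, and $m(\vartheta)=1$ by \eqref{sharp}. The limit is again even and non-increasing in $|x_1|$, so it satisfies \eqref{tail}.

\emph{Step 3: the maximizer is a traveling pair.} Equality holds in \eqref{sharp} at $\vartheta$. Differentiating along the segment from $\vartheta$ to any admissible $\vartheta'$, we get
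\[
\int_\BH\big(\Psi_\vartheta-Wx_2-\gamma\big)(\vartheta'-\vartheta)\,dx\le0,\qquad \gamma:=\frac32J_*>0 .
\]
Hence, almost everywhere, $\vartheta=1$ where $\Psi_\vartheta-Wx_2>\gamma$ and $\vartheta=0$ where $\Psi_\vartheta-Wx_2<\gamma$. Applying (S) to the superlevel sets of $\vartheta$ shows that $\Psi_\vartheta$ is strictly decreasing in $|x_1|$. So the set where $\Psi_\vartheta-Wx_2=\gamma$ is null, and $\vartheta=\one_D$ with
\[
D:=\{x\in\BH:\ \Psi_\vartheta(x)-Wx_2>\gamma\}.
\]
This set is open and non-empty, and it is bounded by \eqref{disk} and \eqref{tail}. Its closure avoids the axis because $\gamma>0$. Thus \eqref{steady} holds.
\end{proof}

\appendix
\section{Calculus Lemmas for the Wedge}\label{sec:app}

Recall that $0<\al<1$, $\s=1-\al$ and $p=2-\al$. Integrating the identity
\[
\frac d{dt}\big[t(1+t^2)^{-\al/2}\big]=\s(1+t^2)^{-\al/2}+\al(1+t^2)^{-1-\al/2}
\]
gives
\begin{equation}\label{asym}
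\int_0^T(1+t^2)^{-\al/2}dt=\frac{T^\s}\s-b_\al+o(1)\qquad\text{as }T\to\infty .
\end{equation}
A substitution in \eqref{defI} gives $I(\phi)=\int_0^{\cot\phi}(1+t^2)^{-\al/2}dt-b_\al$. Therefore
\begin{equation}\label{Iends}
I(\phi)=\frac{\phi^{-\s}}\s-2b_\al+o(1)\quad(\phi\to0),\qquad I(\phi)=O\big((\pi-\phi)^{-\s}\big)\quad(\phi\to\pi).
\end{equation}
For $0<\beta<\frac\pi2$, let
\[
M(\beta):=2^{-\s}(\cos\beta)^{-p}I(\beta)-I(2\beta).
\]
Equation \eqref{angle} is the equation $M(\beta)=0$.

\begin{lem}\label{lem:wedge}
Let $\Sigma:=\{0<\arg y<\beta\}$ and $x:=(\cos\beta,\sin\beta)$. Then
\[
\al p\int_{\R^2}\Gamma(x,y)(\one_\Sigma-\one_{\Sigma^*})(y)\,dy=
\begin{cases}
(\sin2\beta)^pM(\beta),&0<\beta<\frac\pi2,\\
-2b_\al,&\beta=\frac\pi2.
\end{cases}
\]
\end{lem}

\begin{proof}
We use polar coordinates for $y$, with $\phi\in(0,\pi)$ the angle between $x$ and $y$. The left-hand side equals $p\int_0^\beta q-p\int_\beta^{2\beta}q$, where
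\[
q(\phi):=\int_0^\infty\big(d(r)^{-\al}-r^{-\al}-\al r^{-1-\al}\cos\phi\big)\,r\,dr,\qquad d(r)^2:=(r-\cos\phi)^2+\sin^2\phi .
\]
As $T\to\infty$,
\[
\int_0^Td^{-\al}(r-\cos\phi)\,dr=\frac{d(T)^p-1}p=\frac{T^p-1}p-T^\s\cos\phi+o(1).
\]
By the substitution $r=\cos\phi+t\sin\phi$ and \eqref{asym},
\[
\int_0^Td^{-\al}dr=\frac{T^\s}\s+(\sin\phi)^\s I(\phi)+o(1).
\]
The growing terms cancel in the definition of $q$, and we are left with
\[
pq(\phi)=p\cos\phi\,(\sin\phi)^\s I(\phi)-1=H'(\phi),\qquad H(\phi):=(\sin\phi)^pI(\phi).
\]
By \eqref{Iends}, $H$ tends to zero at $0$ and at $\pi$. So the left-hand side in the lemma equals $2H(\beta)-H(2\beta)$, which is the stated value.
\end{proof}

\begin{lem}\label{lem:root}
There is $\beta_\al\in(0,\frac\pi2)$ such that $M>0$ on $(0,\beta_\al)$ and $M<0$ on $(\beta_\al,\frac\pi2)$. Moreover, $\beta_\al\to\frac\pi2$ as $\al\to0$, and $\beta_\al/\sqrt\s\to2\sqrt{\ln2}$ as $\al\to1$.
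\end{lem}

\begin{proof}
Since $I'(\phi)=-(\sin\phi)^{-p}$, the two terms of $M'$ that contain $I'$ cancel, and
\[
M'(\beta)=2^{-\s}p\sin\beta\,(\cos\beta)^{-p-1}I(\beta).
\]
On $(0,\frac\pi2)$ the function $I$ decreases strictly from $+\infty$ to $-b_\al<0$. So $M$ first increases and then decreases strictly. By \eqref{Iends}, $M(0^+)=2b_\al(1-2^{-\s})>0$, and $M(\beta)\to-\infty$ as $\beta\to\frac\pi2$. This proves the first claim.

As $\al\to0$, we have $I(\phi)\to\cot\phi$, and so $M(\beta)\to\tan\beta>0$ for each fixed $\beta$. Hence $\beta_\al\to\frac\pi2$.

Finally, let $\al\to1$, and take $\beta=c\sqrt\s$ with $c>0$ fixed. Then
\[
\s I(\beta)\to-1,\qquad I(\beta)-I(2\beta)\to\ln2,\qquad \frac{2^{-\s}(\cos\beta)^{-p}-1}\s\to\frac{c^2}2-\ln2 .
\]
Therefore $M(\beta)\to2\ln2-c^2/2$, which changes sign at $c=2\sqrt{\ln2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACJSW} K.~Abe, K.~Choi, I.-J.~Jeong, Y.-J.~Sim and K.~Woo, \emph{Existence and stability of Sadovskii vortices: from patch to smooth vortices}, arXiv:2507.00910.

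\bibitem{AS} M.~Allen and M.~Smit Vega Garcia, \emph{The fractional unstable obstacle problem}, Nonlinear Anal. 193 (2020).

\bibitem{AF} C.~J.~Amick and L.~E.~Fraenkel, \emph{The uniqueness of Hill's spherical vortex}, Arch. Rational Mech. Anal. 92 (1986).

\bibitem{BL} T.~B.~Benjamin and M.~J.~Lighthill, \emph{On cnoidal waves and bores}, Proc. Roy. Soc. London A 224 (1954).

\bibitem{dBS} A.~de Bouard and J.-C.~Saut, \emph{Solitary waves of generalized Kadomtsev--Petviashvili equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997).

\bibitem{Bur1} G.~R.~Burton, \emph{Steady symmetric vortex pairs and rearrangements}, Proc. Roy. Soc. Edinburgh A 108 (1988).

\bibitem{Bur2} G.~R.~Burton, \emph{Uniqueness for the circular vortex-pair in a uniform flow}, Proc. Roy. Soc. London A 452 (1996).

\bibitem{CS} L.~Caffarelli and L.~Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

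\bibitem{CQZZ1} D.~Cao, G.~Qin, W.~Zhan and C.~Zou, \emph{Existence and regularity of co-rotating and traveling-wave vortex solutions for the generalized SQG equation}, J. Differential Equations 299 (2021).

\bibitem{CQZZ2} D.~Cao, G.~Qin, W.~Zhan and C.~Zou, \emph{Existence and stability of smooth traveling circular pairs for the generalized surface quasi-geostrophic equation}, Int. Math. Res. Not. (2023).

\bibitem{CQZZ3} D.~Cao, G.~Qin, W.~Zhan and C.~Zou, \emph{Global solutions for the generalized SQG equation and rearrangements}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem{CJS} K.~Choi, I.-J.~Jeong and Y.-J.~Sim, \emph{On existence of Sadovskii vortex patch: a touching pair of symmetric counter-rotating uniform vortices}, Ann. PDE 11 (2025).

\bibitem{CMT} P.~Constantin, A.~J.~Majda and E.~Tabak, \emph{Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}, Nonlinearity 7 (1994).

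\bibitem{CFMR} D.~C\'ordoba, M.~A.~Fontelos, A.~M.~Mancho and J.~L.~Rodrigo, \emph{Evidence of singularities for a family of contour dynamics equations}, Proc. Natl. Acad. Sci. USA 102 (2005).

\bibitem{dPMW} M.~del Pino, M.~Musso and J.~Wei, \emph{Nondegeneracy of the Sadovskii vortex}, arXiv:2609.13362.

\bibitem{GH} C.~Garc\'ia and S.~V.~Haziot, \emph{Global bifurcation for corotating and counter-rotating vortex pairs}, Comm. Math. Phys. 402 (2023).

\bibitem{GPSY} J.~G\'omez-Serrano, J.~Park, J.~Shi and Y.~Yao, \emph{Symmetry in stationary and uniformly rotating solutions of active scalar equations}, Duke Math. J. 170 (2021).

\bibitem{GP} J.~G\'omez-Serrano and M.~Pasquariello, \emph{Self-similar solutions for the gSQG patch equations}, arXiv:2610.32857.

\bibitem{GS} P.~Gravejat and D.~Smets, \emph{Smooth travelling-wave solutions to the inviscid surface quasi-geostrophic equation}, Int. Math. Res. Not. (2019).

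\bibitem{HM} T.~Hmidi and J.~Mateu, \emph{Existence of corotating and counter-rotating vortex pairs for active scalar equations}, Comm. Math. Phys. 350 (2017).

\bibitem{HT} D.~Huang and J.~Tong, \emph{Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation}, Arch. Ration. Mech. Anal. 249 (2025).

\bibitem{HTZ} D.~Huang, J.~Tong and X.~Zheng, \emph{Uniformly rotating vortex patches with 90-degree corners}, arXiv:2608.13134.

\bibitem{KRYZ} A.~Kiselev, L.~Ryzhik, Y.~Yao and A.~Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. 184 (2016).

\bibitem{Pie} R.~T.~Pierrehumbert, \emph{A family of steady, translating vortex pairs with distributed vorticity}, J. Fluid Mech. 99 (1980).

\bibitem{Sad} V.~S.~Sadovskii, \emph{Vortex regions in a potential stream with a jump of Bernoulli's constant at the boundary}, J. Appl. Math. Mech. 35 (1971).

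\bibitem{ST} P.~G.~Saffman and S.~Tanveer, \emph{The touching pair of equal and opposite uniform vortices}, Phys. Fluids 25 (1982).

\bibitem{Tur} B.~Turkington, \emph{On steady vortex flow in two dimensions, I, II}, Comm. Partial Differential Equations 8 (1983).

\bibitem{Wei} G.~S.~Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999).

\bibitem{Rig} \emph{Geometric rigidity of variational Sadovskii vortices}, preprint, arXiv:2612.16260.

\bibitem{Var} \emph{A new variational approach to the Sadovskii vortices}, preprint, arXiv:2612.16441.

\end{thebibliography}
\end{document}
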